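# The points of the trianguline variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all points of the trianguline variety, in every rank and over every $p$-adic field. This proves the local companion points conjecture with no hypothesis on the weights or the parameters. In particular, every trianguline representation, together with the parameter of any of its triangulations, lies on the trianguline variety. We also show that the fibres of the weight map are equidimensional.

## 1. Introduction

Let $K/\mathbb Q_p$ have degree $n$. Let $L/\mathbb Q_p$ be a finite extension, with residue field $\mathbb F$, such that $\Sigma=\operatorname{Hom}(K,L)$ has $n$ elements. Let $\mathcal T$ be the rigid space of continuous characters of $K^\times$. It is smooth of dimension $n+1$, and the weight map $(\mathrm{wt}_\sigma)_\sigma:\mathcal T\to\mathbb A^\Sigma$ is smooth. The *algebraic* characters are the $z^{\mathbf k}=\prod_\sigma\sigma^{k_\sigma}$ with $\mathbf k\in\mathbb Z^\Sigma$. We normalize $\mathrm{wt}_\sigma(z^{\mathbf k})=k_\sigma$, so the cyclotomic character $\chi$ has all weights $1$.

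Let $D$ be a $(\varphi,\Gamma)$-module of rank $d$ over the Robba ring $\mathcal R$ of $K$. A *triangulation with parameter* $\delta=(\delta_1,\dots,\delta_d)\in\mathcal T^d$ is a filtration $0=D_0\subset\dots\subset D_d=D$ with $D_i/D_{i-1}\cong\mathcal R(\delta_i)$. We always allow finite extensions of the coefficient field. Call $\delta$ *regular* if no ratio $\delta_i/\delta_j$ with $i\ne j$ equals $z^{-\mathbf k}$ or $\chi z^{\mathbf k}$ for some $\mathbf k\in\mathbb Z_{\ge0}^\Sigma$.

Fix a continuous $\bar\rho:G_K\to\mathrm{GL}_d(\mathbb F)$, and let $\mathfrak X_{\bar\rho}$ be the generic fibre of its framed deformation space. The *trianguline variety*
$$X_{\rm tri}(\bar\rho)\subset\mathfrak X_{\bar\rho}\times\mathcal T^d$$
is the Zariski closure of the set of $(\rho,\delta)$ such that $\delta$ is regular and is the parameter of a triangulation of $D_{\rm rig}(\rho)$ [BHS1]. It is the local counterpart of an eigenvariety.

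Since it is defined as a closure, its points are not evident. The *local companion points conjecture* predicts them. It is the local form of conjectures of Breuil [Br] and Hansen [Ha, Conjecture 1.2.5]; see [BHS2, §4.2] and [Qi].

Suppose that $i<j$, that $\sigma\in\Sigma$, and that $k=\mathrm{wt}_\sigma\delta_j-\mathrm{wt}_\sigma\delta_i$ is a positive integer. The associated *move* replaces $(\delta_i,\delta_j)$ by $(\delta_i\sigma^k,\delta_j\sigma^{-k})$, and so exchanges these two weights. Write $\delta'\uparrow\delta$ if $\delta$ is obtained from $\delta'$ by a finite, possibly empty, sequence of moves. This is the usual strong linkage order.

**Theorem A.** *A point $(\rho,\delta)\in\mathfrak X_{\bar\rho}\times\mathcal T^d$ lies on $X_{\rm tri}(\bar\rho)$ if and only if $D_{\rm rig}(\rho)$ has a triangulation whose parameter $\delta'$ satisfies $\delta'\uparrow\delta$.*

**Theorem B.** *Every nonempty fibre of the weight map $X_{\rm tri}(\bar\rho)\to\mathbb A^{nd}$ is equidimensional of dimension $d^2+n\binom d2$.*

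### Previous results

- Kedlaya, Pottharst and Xiao showed that every point of $X_{\rm tri}(\bar\rho)$ is trianguline, with parameter equal to $\delta$ up to algebraic characters [KPX, Theorem 6.3.13].
- Breuil, Hellmann and Schraen found the points above a crystalline $\rho$ with distinct Hodge–Tate weights and generic Frobenius eigenvalues [BHS2, Theorem 4.2.3]. Wu removed the condition on the weights for such $\rho$ [Wu1].
- He treated Steinberg representations under an additional hypothesis on the trianguline variety [He].
- Qian obtained the most general previous result [Qi]. He drops the crystalline hypothesis but keeps regularity conditions, including that the $\sigma$-Sen weights are distinct for every $\sigma$. His statement and proof use the local model of [BHS2].

Theorem A has no such hypotheses. Weights may repeat, and any number of the ratios $\delta_i/\delta_j$ may be algebraic or $\chi$ times algebraic. In these cases triangulations can move in positive-dimensional families, and their deformations can be obstructed. To my knowledge, even the case $\delta'=\delta$ was open in general. The new content is the "if" direction and Theorem B. The "only if" direction is a refinement of [KPX], included with proof.

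### Method

The passage to Galois representations uses an idea of Kedlaya and Liu [KL]. A property of one fibre of a family of $(\varphi,\Gamma)$-modules is spread out by approximation on a single closed annulus, and is then propagated by Frobenius. In this way they show that a family which is étale at one point comes from Galois representations near that point. We may therefore build our deformations by induction on the rank among all $(\varphi,\Gamma)$-modules, and return to Galois representations only at the end. The same spreading argument (Lemma 2.1) is used in constructing the charts and the subfamilies that the induction needs.

The main new estimate is Proposition 5.1. Among trianguline modules of fixed weights, containing $r$ copies of a given character after inverting $t$ is a condition of codimension at least $r^2/2$. Here we count modules without a chosen triangulation.

This estimate removes the obstructions to extending deformations, following the strategy of Emerton and Gee for crystalline lifts [EG]. It also reduces each move to a generic point of a hyperplane, as in the classical construction of embeddings of Verma modules.

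## 2. Preliminaries

Points of rigid spaces are $\overline L$-points, and we enlarge $L$ when convenient. To *shrink* a space is to replace it by a nonempty connected affinoid open, containing the point under discussion if there is one. By Baire's theorem, an irreducible rigid space is not a countable union of proper analytic subsets.

A *module* is a $(\varphi,\Gamma)$-module with coefficients in a finite extension of $L$. A *family* is a $(\varphi,\Gamma)$-module over a rigid space, in the sense of [KPX]. Families can equivalently be described as vector bundles on relative annuli [KPX, §2.2]. We write $h^i=\dim H^i$. We use the following standard results.

**(F1) Rank one** [KPX, §6.2]. Every rank one module is $\mathcal R(\delta)$ for a unique $\delta$, and $T_\delta\mathcal T\cong H^1(\mathcal R)$. Up to a unit, $t=\prod_\sigma t_\sigma$, with the $t_\sigma$ pairwise comaximal. Put $t^{\mathbf k}=\prod t_\sigma^{k_\sigma}$. The nonzero submodules of $\mathcal R(\delta)$ are the $t^{\mathbf k}\mathcal R(\delta)\cong\mathcal R(\delta z^{\mathbf k})$ with $\mathbf k\ge0$.

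Kernels, images and saturations of modules are modules. By taking determinants, an inclusion of modules of equal rank becomes an isomorphism after inverting $t$. Thus the objects $D[1/t]$ form an abelian category of finite length, and subobjects of $D[1/t]$ correspond to saturated submodules of $D$. The object $\mathcal R(\delta)[1/t]$ is simple, has only scalar endomorphisms, and determines $\delta$ up to an algebraic character.

**(F2) Cohomology** [Li], [KPX, §4.4]. The cohomology of a family over an affinoid algebra $A$ is computed, compatibly with base change, by a complex $C^0\to C^1\to C^2$ of finite projective $A$-modules. The groups $H^0$ and $H^1$ classify morphisms and extensions. For a module $D$,
$$h^0(D)-h^1(D)+h^2(D)=-n\operatorname{rk}D,\qquad H^2(D)^\vee\cong H^0(D^\vee(\chi)).$$
In particular $\delta$ is regular if and only if $H^0$ and $H^2$ of $\mathcal R(\delta_i/\delta_j)$ vanish for all $i\neq j$. This is a dense Zariski open condition.

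Morphisms between two families are represented by the closed subspace $\ker(C^0\to C^1)$ of a vector bundle. Isomorphisms are represented as well, as pairs of mutually inverse morphisms.

**(F3) Sen theory** [KPX, §§3.2, 6.2], [Wu2, Appendix A]. For a family $D$ over $A$, the Sen module $S_\sigma(D)=(D/t_\sigma D)^{\varphi=1}$ is projective of rank $\operatorname{rk}D$ over $K(\mu_{p^\infty})\otimes_{K,\sigma}A$. Its formation is exact and commutes with base change and tensor operations.

It carries the Sen operator $\Theta$, whose characteristic polynomial has coefficients in $A$. The roots are the *$\sigma$-weights* of $D$. The $\sigma$-weight of $\mathcal R(\delta)$ is $\mathrm{wt}_\sigma\delta$. Over a field, $h^0(D/t_\sigma D)$ is the corank of $\Theta$.

A $\Gamma$-stable submodule $F\subset S_\sigma(D)$ with projective quotient determines a family $t_\sigma D\subset D_F\subset D$, compatibly with base change. Passing from $D$ to $D_F$ increases the weights of $S_\sigma(D)/F$ by $1$ and leaves all other weights unchanged. Over a field, every module between $t_\sigma D$ and $D$ arises in this way.

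**(F4) Global triangulation** [KPX, Corollary 6.3.10], as used in [BHS1, Théorème 2.6]. A *regular pair* $(D,\delta)$ consists of a module and a regular parameter of one of its triangulations. A family $(D_X,\delta_X)$ over a reduced space $X$ is *densely regular* if the regular pairs are Zariski dense in $X$.

In that case the regular pairs form a Zariski open subset of $X$. If $X$ is a closed disc, $D_X$ has a filtration by coherent $(\varphi,\Gamma)$-stable submodules $F_i$ which specializes to the triangulation at each regular pair. Moreover $F_i/F_{i-1}$ embeds in $\mathcal R_X(\delta_{X,i})$ with cokernel killed by a power of $t$.

**(F5) Étale modules** [Ke]. If $\det D=\mathcal R(\eta)$, put $\deg D=-v_L(\eta(\varpi))\in\mathbb Z$, where $\varpi$ is a uniformizer of $K$. The slopes $\deg/\operatorname{rk}$ of submodules of $D$ are bounded above. The module $D$ is étale if and only if $\deg D=0$ and all its submodules have degree at most $0$.

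Étale modules are closed under extensions, and $D_{\rm rig}$ is an exact equivalence from Galois representations to étale modules. The functor $D_{\rm rig}$ is also defined on families [BC], [KL].

**(F6) The Kedlaya–Liu theorem** [KL, Theorem 0.2]. If a family over an affinoid has étale fibre at $x$, then over an affinoid neighbourhood of $x$ it is $D_{\rm rig}$ of a family of Galois representations.

The next lemma is a linear version of the argument of [KL, §7].

**Lemma 2.1.** *If a morphism of families $f:D\to D'$ is surjective on the fibre at $x$, then it is surjective over an affinoid neighbourhood of $x$.*

*Proof.* Choose $c>0$ so that $f$ is defined, and $f_x$ is surjective, on the annulus indexed by $(0,c]$. On the closed annulus indexed by $[c/p,c]$, lift a linear right inverse of $f_x$ to a linear map $g:D'\to D$. Then $fg-1=\sum a_ie_i$, where the $e_i$ are endomorphisms and the $a_i$ are functions on the base vanishing at $x$.

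On the neighbourhood $\{|a_i|\le|p|^N\}$ with $N$ large, $fg-1$ is topologically nilpotent. So $f$ is surjective on this closed annulus. Pullback by $\varphi^m$ gives surjectivity on $[c/p^{m+1},c/p^m]$ for all $m\geq 0$, over the same neighbourhood. Hence $f$ is surjective. ∎

## 3. Charts and limit pairs

For a family $D_X$, a tangent vector at $x\in X$ gives a self-extension of $D_x$. This defines the Kodaira–Spencer map
$$\kappa_x:T_xX\to H^1(\mathcal End\,D_x).$$

A *chart* is a connected affinoid $U$ with a family $D_U$ having the following property. Given a surjection $A'\to A$ of finite local $L$-algebras and an $A$-point of $U$, every lift to $A'$ of the induced family over $A$ comes from a lift of the point.

Let $U$ be a chart. Then every $\kappa_u$ is surjective. For any family $D_X$ of the same rank, the space $\mathrm{Isom}(D_X,D_U)$ over $X\times U$ is smooth over $X$, by the infinitesimal criterion. Taking $X=U$, its relative dimension along the identity section is
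$$e=\dim\ker\kappa_u+h^0(\mathcal End\,D_u).\tag{1}$$
So this number is independent of $u$.

The next result is due to Hellmann, Hernandez and Schraen; see [EGH, §5.1], and [Mi] for a stronger theorem. We include a short proof, which uses Liu's device of embedding a module in an étale one [Li].

**Proposition 3.1.** *Every module $D$ is a fibre of a chart.*

*Proof.* After an unramified twist, all submodules of $D$ have degree at most $0$. We construct modules $D=V_0\subset V_1\subset\cdots$ with this same property.

Suppose that $\deg V_m<0$. Let $N\subset V_m$ be the largest submodule of degree $0$. It is saturated and proper. Choose $\eta$ such that $\deg\mathcal R(\eta)=1$ and, for some $\sigma$, $\mathrm{wt}_\sigma\eta$ is not congruent modulo $\mathbb Z$ to a $\sigma$-weight of $V_m$. By (F2),
$$H^2(N(\eta^{-1}))=0,\qquad H^1((V_m/N)(\eta^{-1}))\ne0.$$
So there is an extension $0\to V_m\to V_{m+1}\to\mathcal R(\eta)\to0$ which is nonsplit modulo $N$.

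If $M\subset V_{m+1}$ had positive degree, then $M$ would surject onto $\mathcal R(\eta)$ and $M\cap V_m$ would have degree $0$. Then $M\cap V_m\subset N$, and $M$ would split the extension modulo $N$. So all submodules of $V_{m+1}$ have degree at most $0$.

The degree rises by $1$ at each step. We therefore reach an exact sequence $0\to D\to V\to Q\to0$ with $V=D_{\rm rig}(\rho)$ étale. By the choice of weights, $H^2(\mathcal Hom(Q,D))=0$.

Over the framed deformation space containing $\rho$, form the space of morphisms $f:D_{\rm rig}(\rho')\to Q$. By Lemma 2.1 and (F2), the point $(\rho,V\to Q)$ has a connected affinoid neighbourhood $U$ on which $f$ is surjective and $H^2(\mathcal Hom(Q,\ker f))=0$. Put $D_U=\ker f$.

Consider an $A$-point $(\rho_A,f_A)$ of $U$ and a lift $D_{A'}$ of $\ker f_A$. Since $H^2$ vanishes, the extension $D_{\rm rig}(\rho_A)$ lifts to an extension $V_{A'}$ of $Q\otimes A'$ by $D_{A'}$. This is a successive extension of étale modules, so it is étale. The corresponding representation is free over $A'$, by exactness of the equivalence in (F5). Lifting the basis of $\rho_A$ gives the required $A'$-point of $U$. ∎

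**Definition.** A *limit pair* is a fibre $(D,\delta)$ of a densely regular family. For a chart $U$ of rank $d$, let $Y_U\subset U\times\mathcal T^d$ be the reduced Zariski closure of the set of regular pairs.

**Lemma 3.2.**

1. *A point $(u,\delta)$ lies on $Y_U$ if and only if $(D_u,\delta)$ is a limit pair.*
2. *If the fibres of a family $(D_X,\delta_X)$ over a dense Zariski open subset of $X$ are limit pairs, then all its fibres are limit pairs.*

*Proof.* Points of $Y_U$ give limit pairs by definition.

For any family $(D_X,\delta_X)$, the space $I=\mathrm{Isom}(D_X,D_U)$ maps to $U\times\mathcal T^d$. Since $I\to X$ is smooth, the preimage of a dense Zariski open $X^\circ\subset X$ is dense in $I$. If this preimage maps into $Y_U$, then so does all of $I$.

Apply this to a densely regular family, with $X^\circ$ its set of regular pairs, which is open by (F4). This proves (1). For (2), apply it to a chart through the given fibre and use (1). ∎

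We will prove the following statement, and deduce Theorem A from it in §9.

**Theorem 3.3.** *A pair $(D,\delta)$ is a limit pair if and only if $D$ has a triangulation with parameter $\delta'\uparrow\delta$.*

## 4. The necessary condition

**Proposition 4.1.** *If $(D,\delta)$ is a limit pair, then $D$ has a triangulation with parameter $\delta'\uparrow\delta$. In particular, the $\sigma$-weights of $D$ are the $\mathrm{wt}_\sigma\delta_i$, and the Jordan–Hölder factors of $D[1/t]$ are the $\mathcal R(\delta_i)[1/t]$.*

*Proof.* We may assume that the pair is not regular. In a densely regular family containing it, choose an irreducible curve through the given point which meets the regular locus. Normalize the curve and shrink it. We obtain a family over a closed disc $X$, with fibre $(D,\delta)$ at $0$ and regular pairs elsewhere.

Let $F_i$ be the filtration in (F4). The quotient $D_X/F_i$ is torsion free. So $F_i$ is a reflexive sheaf on the product of $X$ with an annulus. This product is a regular surface, so $F_i$ is locally free. Also $\varphi^*F_i=F_i$, because both are saturated of the same rank and one contains the other.

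Thus $F_i$ is a family. Its $\sigma$-Sen polynomial is $\prod_{a\le i}(T-\mathrm{wt}_\sigma\delta_{X,a})$, since this holds away from $0$.

By torsion freeness, the fibre $M_i$ of $F_i$ at $0$ injects into $D$. We have $(M_i/M_{i-1})[1/t]\cong\mathcal R(\delta_i)[1/t]$. The saturations $D_i$ of the $M_i$ therefore form a triangulation, with a parameter $\delta'$ such that each $\delta_i/\delta_i'$ is algebraic.

The inclusion $M_i\subset D_i$ is a composite of inclusions of the kind described in (F3). Hence the $\sigma$-weights of $M_i$ are obtained from those of $D_i$, in some order, by adding nonnegative integers.

It remains to apply the tableau criterion for the Bruhat order, whose proof we recall. Algebraic characters are determined by their weights, so we may treat one $\sigma$ and one coset of $\mathbb Z$ at a time. After translation, the weights of $\delta$ and $\delta'$ in this coset form integer sequences $h$ and $h'$. They are permutations of each other, since $M_d=D_d$. Put
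$$c_h(a,m)=\#\{b\le a:h_b\ge m\}.$$
We have shown that $c_h\ge c_{h'}$.

Suppose that $h\ne h'$, and let $i$ be the first index at which they differ. Then $h_i>h'_i$. Let $j>i$ be minimal with $h'_i<h'_j\le h_i$. Exchanging $h'_i$ and $h'_j$ is a move. It raises $c_{h'}(a,m)$ by $1$ when $i\le a<j$ and $h'_i<m\le h'_j$, and changes no other value.

For such $(a,m)$, the first $a$ terms of $h$ contain more elements of $[m,h_i]$ than the first $a$ terms of $h'$, by minimality of $j$. Adding the inequality $c_h(a,h_i+1)\ge c_{h'}(a,h_i+1)$ gives $c_h(a,m)>c_{h'}(a,m)$. So $c_h\ge c_{h'}$ still holds after the move. Repeating this, we reach $h$. ∎

## 5. Counting trianguline modules of fixed weights

Let $D_X$ be a family over a smooth connected affinoid. Put
$$\mu_x(D_X)=\operatorname{rk}\kappa_x-h^0(\mathcal End\,D_x),\qquad\mu(D_X)=\max_x\mu_x(D_X).$$

Let $C^\bullet$ compute the cohomology of $\mathcal End\,D_X$. The Kodaira–Spencer map of the family lifts to a map from the tangent bundle $T_X$ to $C^1$, and
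$$\mu_x=\operatorname{rk}(T_xX\oplus C^0_x\to C^1_x)-\operatorname{rk}C^0.$$
So the maximum is attained on a dense Zariski open set, and shrinking $X$ does not change $\mu$.

For a module $D$ and a character $\eta$, put
$$\varepsilon_\eta(D)=\dim\operatorname{Hom}(\mathcal R(\eta)[1/t],D[1/t]).$$
By (F3), this equals $h^0(t^{-m}D(\eta^{-1}))$ for all $m$ beyond a bound depending only on the weights. Hence $\varepsilon_\eta$ is upper semicontinuous in families with constant weights.

**Proposition 5.1.** *Let $D_X$ be a family of rank $d$ over a smooth connected affinoid. Assume:*

$(*)$ *The weights of $D_X$ are constant. There are $\delta_1,\dots,\delta_d:X\to\mathcal T$ with constant weights such that, for every $x$, the Jordan–Hölder factors of $D_x[1/t]$ are the $\mathcal R(\delta_{a,x})[1/t]$.*

*Let $\eta$ be a fixed character and $r\ge0$ an integer with $\varepsilon_\eta(D_x)\ge r$ for all $x$. Then*
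$$\mu(D_X)\le n\binom d2-\frac{r^2}2.$$

*Proof.* We use induction on $d$, the case $d=0$ being trivial. In Steps 1–4 we assume that $r\ge1$. After twisting, $\eta=1$. After shrinking $X$ and increasing $r$, we have $\varepsilon_1(D_x)=r$ for all $x$.

**Step 1: a subfamily of rank $r$.** Take $m$ large. Shrink $X$ so that the cohomology of $t^{-m}D_X$ is free, and hence commutes with base change. Let $v_1,\dots,v_r$ be a basis of its $H^0$. By (F1), these vectors span a copy of $\mathcal R[1/t]^r$ in each $D_x[1/t]$.

We saturate them one at a time. Choose $\mathbf k\in\mathbb Z^\Sigma$ so that $w=t^{\mathbf k}v_1$ lies in $D_X$ and is divisible by no $t_\sigma$. This is possible because divisibility is bounded on any one fibre. Then $w$ defines a nonzero element of each $S_\sigma(D_X(z^{-\mathbf k}))$. So for a general $x$, the vector $w_x$ is divisible by no $t_\sigma$.

By (F1), $w_x$ generates a saturated submodule. Apply Lemma 2.1 to the dual of $\mathcal R_X(z^{\mathbf k})\to D_X$. After shrinking, the quotient $D_X/\mathcal R_Xw$ is a family. Repeat with the image of $v_2$ in this quotient, and so on. We obtain an exact sequence of families
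$$0\to M_X\to D_X\to W_X\to0,\qquad M_X[1/t]\cong\mathcal R_X[1/t]^r.$$

The Sen polynomials of $W_X$ divide constant polynomials, so they are constant. Since $\delta_a$ has constant weights, the locus where it is algebraic is Zariski closed. After shrinking, each $\delta_a$ is algebraic everywhere or nowhere. Removing $r$ of the algebraic ones shows that $W_X$ satisfies $(*)$.

Shrink again so that $r'=\varepsilon_{\chi^{-1}}(W_x)$ is constant. By induction,
$$\mu(W_X)\le n\binom{d-r}2-\frac{r'^2}2.\tag{2}$$

**Step 2: the moduli of $M_X$.** Fix $x$ and put $N=\mathcal End\,M_x$. Since $M_X[1/t]$ is constant, the Kodaira–Spencer classes of $M_X$ vanish in $H^1(t^{-m}N)$ for large $m$. For large $m$ we also have $h^0(t^{-m}N)=r^2$. The exact sequence
$$0\to H^0(N)\to H^0(t^{-m}N)\to H^0(t^{-m}N/N)\to H^1(N)\to H^1(t^{-m}N)$$
gives $\mu_x(M_X)\le h^0(t^{-m}N/N)-r^2$.

Filter $t^{-m}N/N$ by powers of $t$. By (F3), $h^0(t^{-m}N/N)$ is at most the number of weights of $N$, over all $\sigma$, which are positive integers. The $\sigma$-weights of $N$ are the differences of the $r$ $\sigma$-weights of $M_x$. At most $\binom r2$ of these differences are positive integers. Therefore
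$$\mu(M_X)\le n\binom r2-r^2.\tag{3}$$

**Step 3: the extension.** Let $\mathfrak p\subset\mathcal End\,D_x$ be the stabilizer of $M_x$. There is an exact sequence $0\to\mathfrak n\to\mathfrak p\to\mathfrak l\to0$, where
$$\mathfrak n=\mathcal Hom(W_x,M_x),\qquad\mathfrak l=\mathcal End\,M_x\oplus\mathcal End\,W_x.$$
The map $\kappa_x$ factors through $H^1(\mathfrak p)$. Its projection to $H^1(\mathfrak l)$ is the pair of Kodaira–Spencer maps of $M_X$ and $W_X$.

The kernel of $H^1(\mathfrak p)\to H^1(\mathfrak l)$ has dimension
$$h^1(\mathfrak n)-h^0(\mathfrak l)+h^0(\mathfrak p)-h^0(\mathfrak n).$$
Since $h^0(\mathfrak p)\le h^0(\mathcal End\,D_x)$, it follows that
$$\mu_x(D_X)\le\mu_x(M_X)+\mu_x(W_X)+h^1(\mathfrak n)-h^0(\mathfrak n).$$
By (F2),
$$h^1(\mathfrak n)-h^0(\mathfrak n)=nr(d-r)+\dim\operatorname{Hom}(M_x,W_x(\chi))\le nr(d-r)+rr'.$$
The last inequality follows by inverting $t$.

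**Step 4: the total.** Combining Step 3 with (2) and (3), we get
$$\mu(D_X)\le n\binom d2-r^2+rr'-\frac{r'^2}2=n\binom d2-\frac{r^2}2-\frac{(r-r')^2}2.$$
This proves the proposition in rank $d$ for $r\ge1$.

**Step 5: the case $r=0$.** Each $D_x[1/t]$ has a simple subobject. So the closed sets $\{x:\varepsilon_1(D_x(\delta_{a,x}^{-1}))\ge1\}$, for $1\le a\le d$, cover $X$. One of them is all of $X$.

For that $a$, the twist $D_X(\delta_a^{-1})$ satisfies $(*)$. The case $r=1$ and the integrality of $\mu$ give $\mu(D_X(\delta_a^{-1}))\le n\binom d2-1$. Twisting back changes $\kappa_x$ by the differential of $\delta_a$. This has rank at most $1$, because the weights of $\delta_a$ are constant. Hence $\mu(D_X)\le n\binom d2$. ∎

## 6. The dimension of $Y_U$ and of its weight fibres

For a triangulated module $D$, let $\mathfrak b\subset\mathcal End\,D$ be the stabilizer of the triangulation. The next lemma is a form of Chenevier's construction [Ch]. We write $\mathbb B^N$ for a closed polydisc.

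**Lemma 6.1.** *Let $\Omega=\prod\Omega_a\subset\mathcal T^d$ be a product of affinoid opens, on which $H^2(\mathcal R(\delta_a/\delta_b))=0$ for all $a<b$. Fix finitely many triangulated modules with parameters in $\Omega$. Then they are fibres of a triangulated family over some $S=\Omega\times\mathbb B^N$, whose parameter is the projection to $\Omega$. Moreover, $T_sS\to H^1(\mathfrak b_s)$ is surjective for all $s$.*

*Proof.* For $d=1$ this follows from (F1). In general, let $W$ be such a family for $(\delta_2,\dots,\delta_d)$ and the quotients of the given modules, with base $S'$.

Over $\Omega_1\times S'$, the family $\mathcal Hom(W,\mathcal R(\delta_1))$ has $H^2=0$, so its $H^1$ commutes with base change. Choose generators $c_1,\dots,c_m$ of this $H^1$. Take the extension with class $\sum y_ic_i$ over $\Omega_1\times S'\times\mathbb B^m$, where the $y_i$ are coordinates on $\mathbb B^m$. After rescaling the $c_i$, the given modules occur as fibres.

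Consider the exact sequence
$$H^1(\mathcal Hom(W_s,\mathcal R(\delta_{1,s})))\to H^1(\mathfrak b_s)\to H^1(\mathcal R)\oplus H^1(\mathfrak b_{W_s}).$$
By induction $T_sS$ surjects onto the last term. The directions along $\mathbb B^m$ give the image of the first term. ∎

**Proposition 6.2.** *Let $U$ be a chart of rank $d$, with $e$ as in (1).*

1. *In each fibre of the weight map $Y_U\to\mathbb A^{nd}$, the closed locus $\{\varepsilon_\eta\ge r\}$ has dimension at most $e+n\binom d2-r^2/2$, for every $\eta$ and every $r\geq0$.*
2. *The space $Y_U$ is equidimensional of dimension $e+n\binom d2+nd$.*

*Proof.* (1) Let $X$ be a smooth connected affinoid open in this locus, taken with its reduced structure. By Proposition 4.1, the family on $X$ satisfies $(*)$.

The map $X\to U$ has finite fibres. Indeed, $D_u$ determines the $\delta_a$ up to permutation and algebraic characters, and their weights are fixed. As we are in characteristic $0$, the map $T_xX\to T_uU$ is injective at a general point $x$. At such a point, (1) gives
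$$\dim X\le\operatorname{rk}\kappa_x+\dim\ker\kappa_u=\mu_x(D_X)+e.$$
Now apply Proposition 5.1.

(2) The upper bound follows from the first part with $r=0$. For the lower bound, note that each irreducible component contains a regular pair $(u,\delta)$ lying on no other component. Apply Lemma 6.1 to this pair, with $\Omega$ consisting of regular parameters, and let $s\in S$ correspond to it.

The space $I=\mathrm{Isom}(D_S,D_U)$ is smooth and maps to $Y_U$. At a point above $(s,u)$, the image of the tangent space of $I$ in $T_uU$ is $\kappa_u^{-1}(\operatorname{im}\kappa_s)$.

Regularity gives $H^0(\mathcal End\,D_u/\mathfrak b)=0$. Hence $H^1(\mathfrak b)$ injects into $H^1(\mathcal End\,D_u)$, and $h^0(\mathfrak b)=h^0(\mathcal End\,D_u)$. The image of the tangent space therefore has dimension
$$e-h^0(\mathfrak b)+h^1(\mathfrak b)\ge e+n\binom{d+1}2.$$
A smooth germ in $I$ of this dimension immerses into $U$, and so into $Y_U$. This gives the lower bound. ∎

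## 7. Every triangulation is a limit

**Theorem 7.1.** *If $D$ has a triangulation with parameter $\delta$, then $(D,\delta)$ is a limit pair.*

*Proof.* We use induction on $d$. For $d=1$ the pair is regular. For $d\geq2$, write
$$0\to\mathcal R(\delta_1)\to D\to W\to0.$$
Choose a chart $U$ through $W$. By induction and Lemma 3.2, the pair $(W,(\delta_2,\dots,\delta_d))$ gives a point of $Y_U$. Together with $\delta_1$, it gives a point of $Y_U\times\mathcal T$. Let $B$ be a connected affinoid neighbourhood of that point. It is equidimensional of dimension
$$b=e+n\binom{d-1}2+n(d-1)+(n+1).$$
We now also write $W$ and $\delta_a$ for the universal objects on $B$.

**The jumping loci.** For $r\ge1$, let $B_r\subset B$ be the closed locus where $h^2(W^\vee(\delta_1))\ge r$. We claim that
$$\dim B_r\le b-r-1.\tag{4}$$

By duality, $\varepsilon_{\delta_1\chi^{-1}}(W)\ge r$ at each point of $B_r$. Let $Z$ be an irreducible component of $B_r$, and consider the map
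$$(\mathrm{wt}\,\delta_2,\dots,\mathrm{wt}\,\delta_d,\delta_1):Z\to\mathbb A^{n(d-1)}\times\mathcal T.$$
By Proposition 6.2, its fibres have dimension at most $e+n\binom{d-1}2-\lceil r^2/2\rceil$.

Fix $\sigma$. At each point of $Z$, the object $\mathcal R(\delta_1\chi^{-1})[1/t]$ is a Jordan–Hölder factor of $W[1/t]$. So $\mathrm{wt}_\sigma\delta_1-\mathrm{wt}_\sigma\delta_a$ is an integer for some $a\ge2$. By Baire's theorem, the image of $Z$ lies in a single one of these countably many hypersurfaces. Thus
$$\dim Z\le b-1-\lceil r^2/2\rceil.$$
Since $\lceil r^2/2\rceil\ge r$, this proves (4).

**The space of extensions.** Let $C^0\to C^1\to C^2$ compute the cohomology of $W^\vee(\delta_1)$ over $B$, and put $c_i=\operatorname{rk}C^i$. Let $E$ be the space of cocycles inside the vector bundle $C^1$, with its reduced structure. Over each affinoid open of $E$, the tautological cocycle defines an extension of $W$ by $\mathcal R(\delta_1)$. The pair $(D,\delta)$ is one of the fibres.

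The space $E$ is locally cut out by $c_2$ equations. So each of its irreducible components has dimension at least $b+c_1-c_2$. Over $B_r\setminus B_{r+1}$, the fibres of $E$ have dimension $c_1-c_2+r$. By (4), the preimage of $B_1$ has dimension at most $b+c_1-c_2-1$. It therefore contains no component of $E$.

Over $B\setminus B_1$, the space $E$ is a vector bundle. The points of $B$ at which $(W,(\delta_2,\dots,\delta_d))$ is a regular pair and $(\delta_1,\dots,\delta_d)$ is regular form a dense Zariski open set. Its preimage is therefore a dense Zariski open subset of $E$, and it consists of regular pairs. So $(D,\delta)$ is a limit pair. ∎

## 8. Limit pairs are stable under moves

Fix $\sigma$, indices $i<j$, and an integer $k>0$. Let $H\subset\mathcal T^d$ be the hypersurface
$$\mathrm{wt}_\sigma\delta_j-\mathrm{wt}_\sigma\delta_i=k.$$
Let $\delta\mapsto\delta^\sharp$ be the automorphism of $\mathcal T^d$ which multiplies $\delta_i$ by $\sigma^k$ and $\delta_j$ by $\sigma^{-k}$. On $H$, it is a move.

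Call $\delta\in H$ *subgeneric* if $\mathrm{wt}_\tau\delta_b-\mathrm{wt}_\tau\delta_a\notin\mathbb Z$ whenever $a<b$ and $(\tau,a,b)\ne(\sigma,i,j)$.

We use two change-of-weight operations, of the kind studied in [Wu2]. Let $D$ be a family over a reduced space. Let $h$ be a function such that $\Theta-h$ has corank exactly $1$ on $S_\sigma(D)$ at every point. In the notation of (F3):

- *Raising $h$* replaces $D$ by $D_{\operatorname{im}(\Theta-h)}$. One weight $h$ becomes $h+1$.
- *Lowering $h$* replaces $D$ by $t_\sigma^{-1}D_{\ker(\Theta-h)}$. One weight $h$ becomes $h-1$.

Both operations commute with base change and preserve $D[1/t]$.

Suppose that a module $D'$ is obtained from $D$ by raising $h$, and that $\Theta-h-1$ has corank $1$ on $S_\sigma(D')$. Then lowering $h+1$ recovers $D$. Indeed, $t_\sigma D/t_\sigma D'$ gives a line in $S_\sigma(D')$ on which $\Theta=h+1$, and this line must be the whole kernel.

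**Lemma 8.1.** *If $D$ has a triangulation with subgeneric parameter $\delta\in H$, then $(D,\delta^\sharp)$ is a limit pair.*

*Proof.* For $a<b$, the $\sigma$-weight of $\delta_a/\delta_b$ is not a positive integer, so $H^2(\mathcal R(\delta_a/\delta_b))=0$. The weights and the values at $\varpi$ are local coordinates on $\mathcal T^d$. Take a small polydisc $\Omega$ around $\delta$ in these coordinates, with equal radii.

Let $D_S$, over $S=\Omega\times\mathbb B^N$, be a family as in Lemma 6.1. We require its fibres to include $D$ and one further module $D^*$, specified below. The subspace $S_H=(\Omega\cap H)\times\mathbb B^N$ is a polydisc. Write $h_a$ for the function $\mathrm{wt}_\sigma\delta_a$ on $S$.

**A modified family.** Raise successively $h_i,h_i+1,\dots,h_i+k-1$. If $\Omega$ is small, each is everywhere a simple weight when it is raised. We obtain a family $D'_S$.

Let $S^\circ\subset S$ be the Zariski open set where $\Theta-h_j$ has corank $1$ on $S_\sigma(D'_S)$. Over $S^\circ$, lower successively $h_j,h_j-1,\dots,h_j-k+1$. The first step is allowed by the definition of $S^\circ$. The later steps involve simple weights, again for small $\Omega$. Call the resulting family $D''$.

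Suppose that no two weights of $\delta_s$ for the same embedding differ by an integer. Since $D''_s[1/t]=D_s[1/t]$, the module $D''_s$ has a triangulation with parameter equal to $\delta_s$ up to algebraic characters. Comparing weights shows that this parameter is $\delta_s^\sharp$, which is regular. Such points $s$ are Zariski dense in $S^\circ$, so $(D'',\delta^\sharp)$ is a densely regular family.

At a point $s\in S_H\cap S^\circ$ we have $h_j=h_i+k$. The lowerings then undo the raisings, so $D''_s=D_s$. Thus $(D_s,\delta_s^\sharp)$ is a limit pair for all $s\in S_H\cap S^\circ$. If this set is nonempty, Lemma 3.2(2) gives the same conclusion on all of $S_H$, which proves the lemma.

**Nonemptiness.** We choose $D^*$ so that it gives a point of $S_H\cap S^\circ$. By a small unramified twist of $\delta_i$, choose $\delta^*\in\Omega\cap H$ such that $\eta=\delta_i^*\sigma^k/\delta_j^*$ satisfies $H^2(t_\sigma\mathcal R(\eta))=0$.

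Put $N=\mathcal R(\eta)/t_\sigma\mathcal R(\eta)$. Since $\mathrm{wt}_\sigma\eta=0$, we have $h^0(N)=1$. The Euler characteristic of $N$ is $0$, so $H^1(N)\ne0$. The map $H^1(\mathcal R(\eta))\to H^1(N)$ is surjective. Hence there is an extension
$$0\to\mathcal R(\eta)\to P\to\mathcal R\to0$$
whose class has nonzero image in $H^1(N)$. The connecting map $H^0(\mathcal R/t_\sigma)\to H^1(N)$ is then injective. So $h^0(P/t_\sigma P)=1$, and $\Theta$ has corank $1$ on $S_\sigma(P)$.

Let $P'$ be the pushout of $P(\delta_j^*)$ along $t_\sigma^k\mathcal R(\delta_i^*)\subset\mathcal R(\delta_i^*)$. Put
$$D^*=P'\oplus\bigoplus_{a\ne i,j}\mathcal R(\delta_a^*).$$
Since $i<j$, this module has a triangulation with parameter $\delta^*$. The $k$ raisings replace $P'$ by $P(\delta_j^*)$ and leave the other summands unchanged. On the result, $\Theta-h_j$ has corank $1$. So $D^*$ gives a point of $S_H\cap S^\circ$. ∎

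**Theorem 8.2.** *If $(D,\delta)$ is a limit pair and $\delta\in H$, then $(D,\delta^\sharp)$ is a limit pair.*

*Proof.* Choose a chart $U$ through $D$. Let $Z$ be an irreducible component of $Y_U\cap(U\times H)$ through the given point. By Proposition 6.2(2),
$$\dim Z\ge e+n\binom d2+nd-1.$$
The fibres of the weight map have dimension at most $e+n\binom d2$. So the image of $Z$ in $\mathbb A^{nd}$ lies in no affine subspace of codimension $2$. By Baire's theorem, the points of $Z$ with subgeneric parameter are Zariski dense.

Let $(u,\gamma)$ be such a point. By Proposition 4.1, $D_u$ has a triangulation with parameter $\gamma'\uparrow\gamma$. The result of a move always has $\mathrm{wt}_\tau\gamma_a-\mathrm{wt}_\tau\gamma_b\in\mathbb Z_{>0}$ for some $\tau$ and some $a<b$. A subgeneric parameter has no such difference. Hence $\gamma'=\gamma$.

Lemma 8.1 now gives $(u,\gamma^\sharp)\in Y_U$. Since $Y_U$ is closed and $\sharp$ is an automorphism, the same holds for every point of $Z$. ∎

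Proposition 4.1 proves the "only if" direction of Theorem 3.3. Theorem 7.1 and repeated use of Theorem 8.2 prove the "if" direction.

## 9. Galois representations

*Proof of Theorem A.* By Theorem 3.3, it suffices to show that $(\rho,\delta)$ lies on $X_{\rm tri}(\bar\rho)$ if and only if $(D_{\rm rig}(\rho),\delta)$ is a limit pair. The family on $X_{\rm tri}(\bar\rho)$ is densely regular by definition, which gives one direction.

Conversely, suppose that $(D_{\rm rig}(\rho),\delta)$ is the fibre at $x$ of a densely regular family $(D_X,\delta_X)$. By (F4), the family remains densely regular when we shrink $X$ around $x$. By the Kedlaya–Liu theorem (F6), we may assume that $D_X=D_{\rm rig}(\rho_X)$ for a family of Galois representations $\rho_X$. After shrinking, $\rho_X$ has a basis which specializes to that of $\rho$.

The group $G_K$ is topologically finitely generated. So after shrinking again, $\rho_X$ has power-bounded entries and is congruent to the constant representation $\rho$ modulo $p$. It then defines a morphism $X\to\mathfrak X_{\bar\rho}$.

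The morphism $(\rho_X,\delta_X):X\to\mathfrak X_{\bar\rho}\times\mathcal T^d$ sends a Zariski dense subset into $X_{\rm tri}(\bar\rho)$. It therefore sends $x$ into $X_{\rm tri}(\bar\rho)$. ∎

*Proof of Theorem B.* Every connected affinoid open $U\subset\mathfrak X_{\bar\rho}$ is a chart, by the last paragraph of the proof of Proposition 3.1 with $Q=0$. The kernel of $\kappa_\rho$ is the space of coboundaries $B^1(G_K,\operatorname{ad}\rho)$, so $e=d^2$.

By Lemma 3.2 and the preceding proof, $Y_U=X_{\rm tri}(\bar\rho)\cap(U\times\mathcal T^d)$. By Proposition 6.2(1), each weight fibre has dimension at most $d^2+n\binom d2$. Each fibre is also cut out by $nd$ equations in a space of pure dimension $d^2+n\binom d2+nd$. So all its components have dimension exactly $d^2+n\binom d2$. ∎
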